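\documentclass{amsart}
\usepackage{amssymb}

\newtheorem*{thm}{Theorem}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{thm3}{Theorem 3}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}

\begin{document}

\title{Asymptotic dimension of groups with bounded torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finitely generated group of asymptotic dimension $1$ is
virtually free if and only if its finite subgroups have bounded order. In the
torsion-free case this answers a question of Fujiwara and Whyte. We also
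construct an infinite finitely generated torsion group of asymptotic
dimension $1$.
\end{abstract}

\maketitle

\section{Introduction}

Gentimis \cite{G} and Januszkiewicz--\'Swi\c{a}tkowski \cite{JS} proved that
Gromov's asymptotic dimension \cite{Gro} is at least $2$ for one-ended finitely
presented groups. Hence finitely presented groups of asymptotic dimension $1$
are virtually free. Fujiwara and Whyte \cite{FW} obtained this from a theorem on
geodesic spaces with uniformly generated first homology. Dranishnikov \cite{Dr}
and Margolis \cite{Ma} compared asymptotic and cohomological dimension, again
under finiteness assumptions. Finite generation is not enough, as
$\Z_2\wr\Z$ shows. Fujiwara and Whyte asked whether it is enough for
torsion-free groups \cite[Question 0.4]{FW}.

We prove that it is, and that only unbounded torsion can cause a failure.

\begin{thm1}
Let $G$ be a finitely generated one-ended group whose finite subgroups have
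bounded order. Then $\asdim G\geq 2$.
\end{thm1}

Together with the earlier work this gives a necessary and sufficient condition.

\begin{thm2}
For a finitely generated group $G$ with $\asdim G\leq1$ the following are
equivalent:
\begin{enumerate}
\item $G$ is virtually free;
\item $G$ is finitely presented;
\item the finite subgroups of $G$ have bounded order.
\end{enumerate}
In particular, if $G$ is torsion-free then it is free.
\end{thm2}

The group $\Z_2\wr\Z$ is a direct limit of virtually free groups. We end with an
example showing that even this can fail when the torsion is unbounded.

\begin{thm3}
There is an infinite $2$-generated torsion group of asymptotic dimension $1$
which is not a direct limit of virtually free groups.
\end{thm3}

Theorem 1 is proved by counting von Neumann dimensions. This follows
Kropholler, Linnell and L\"uck \cite{KLL}, who showed that groups of homological
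dimension $1$ satisfying the Atiyah conjecture are locally free. We do not assume
that conjecture. We approximate $G$ by groups acting on cube complexes and prove
for these the integrality statement that we need. The complexes are state
complexes in the spirit of Abrams and Ghrist \cite{AG}. Averaging over colourings
of walls is an idea of Agol \cite{A}. Universality of division rings is combined
with power series also in \cite{SG}. The proof of Theorem 3 iterates a theorem of
Wise, much as Olshanskii and Osin \cite{OO} iterate quotients of large groups.

\section{Preliminaries}

\textbf{Groups}. Let $G$ be an infinite group with a finite generating set $S$
and the word metric. Its Cayley graph has an edge $(g,s)$ from $g$ to $gs$ for
$g\in G$, $s\in S$. Let $F$ be the free group on $S$. Let $G_r$ be the quotient
of $F$ by the words of length at most $r$ that are trivial in $G$. Then $G$ is
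the direct limit of the finitely presented groups $G_r$.

\medskip

\textbf{Asymptotic Dimension}. An \emph{$r$-partition} of $G$ is a partition into
parts of uniformly bounded diameter such that each ball of radius $r$ meets at
most two parts. An \emph{$r$-chain} is a sequence of points with steps of length
at most $r$. Each of the following is equivalent to $\asdim G\leq1$ \cite{Gro}:
\begin{itemize}
\item for every $r$ there is an $r$-partition;
\item for every $r$ there is a $2$-colouring of $G$ whose monochromatic
$r$-chains have uniformly bounded diameter.
\end{itemize}
The asymptotic dimension of a countable group is the supremum of those of its
finitely generated subgroups \cite{DS}.

Let $U\neq U'$ be adjacent parts of an $r$-partition. The set $t$ of oriented
edges from $U$ to $U'$ is called a \emph{track}, and a \emph{face} of $U$.
Reversing its edges gives a face $\bar t$ of $U'$. For a path $p$, let $t(p)$ be
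the number of times $p$ uses an edge of $t$, minus the number of times it uses an
edge of $\bar t$. We write $t(g,w)$ for this number when $p$ starts at $g$ and
reads the word $w$. If $p$ goes from $g$ to $g'$ then
\begin{equation}\label{faces}
\sum_{t\text{ a face of }U}t(p)=\chi_U(g)-\chi_U(g').
\end{equation}
A loop of length at most $r$ meets at most two parts, so every track vanishes on
it.

\medskip

\textbf{Cube Complexes}. Suppose that a cube complex maps to the Salvetti complex
of a right-angled Artin group $A$, and that each vertex link embeds as a full
subcomplex. Then the complex is non-positively curved, and the fundamental group
of each component embeds in $A$ \cite{HW}. Subgroups of $A$ are residually
torsion-free nilpotent \cite{DK}.

\medskip

\textbf{Division Rings}. For a group $N$ let $\mathcal U(N)$ be the algebra of
operators affiliated to its von Neumann algebra \cite{Lu}. Let $N$ be countable
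and residually torsion-free nilpotent, and let $D$ be the division closure of
$\C N$ in $\mathcal U(N)$. We use the following facts.
\begin{itemize}
\item[(D1)] $D$ is a Hughes-free division ring \cite{JL}. For $H\leq N$, the
division subring $D_H$ generated by $\C H$ is the corresponding ring for $H$.
\item[(D2)] $D$ is universal \cite{J}: under any homomorphism from $\C N$ to a
division ring, the rank of the image of a matrix is at most its rank over $D$.
By (D1) this also holds for homomorphisms defined on $\C H$.
\item[(D3)] For each homomorphism $h:N\to\Z$ there is a $\C$-linear derivation of
$D$ taking each $n\in N$ to $h(n)n$.
\end{itemize}
For (D3), note that by Hughes' uniqueness theorem \cite{H}, $D$ is the division
closure of $\C N$ in the Malcev--Neumann ring of a bi-ordering of $N$. The
derivation $\sum a_nn\mapsto\sum h(n)a_nn$ of that ring preserves $\C N$, and so
preserves its division closure.

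Let $1\to N\to\Gamma\to G\to1$ be an extension, and choose lifts $\gamma_g$ of
the elements $g\in G$. The subring of $\mathcal U(\Gamma)$ generated by $D$ and
$\Gamma$ is a crossed product \cite[Chapter 10]{Lu}
\[R=D*G=\bigoplus_{g\in G}D\gamma_g .\]
In particular, an element of $R^a$ has a finite \emph{support} in $G$. For a
finitely generated projective $R$-module $P$, let $\rk P$ be the von Neumann
dimension of $\mathcal U(\Gamma)\otimes_RP$. This rank is additive, $\rk R=1$,
and $\rk P>0$ if $P\neq0$.

For a right $R$-module $M'$ and a left $R$-module $M$ we have
\begin{equation}\label{tor}
\Tor_k^R(M',M)=H_k(G;M'\otimes_DM),
\end{equation}
where $g(u\otimes v)=u\gamma_g^{-1}\otimes\gamma_gv$. Indeed, both sides are
homological $\delta$-functors of $M$ which agree for $k=0$ and vanish on free
modules for $k>0$.

\medskip

\textbf{$K$-theory}. Bartels and Lück \cite{BL} proved that the Farrell--Jones
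assembly map in $K$-theory, for the family of virtually cyclic subgroups, is onto
in degree $0$ for every direct limit of groups acting properly and cocompactly on
finite-dimensional CAT(0) spaces. The maps in the direct system need not be
injective. Their theorem allows coefficients in additive categories, and so
covers crossed products \cite{BL2}.

Moody's induction theorem \cite{Mo} says that for a virtually polycyclic group
$V$, the Grothendieck group $G_0(D*V)$ of finitely generated modules is generated
by modules induced from the rings $D*Q$ with $Q\leq V$ finite.

\section{Main Theorem}

In Lemmas 1--6, $G$ is an infinite finitely generated group with
$\asdim G\leq1$.

\begin{lemma}\label{cut}
If $G$ is one-ended, then every $r$-partition has a track which does not vanish
on all loops.
\end{lemma}

\begin{proof}
Otherwise, for each track $t$ there is a function $f_t:G\to\Z$ with
$t(p)=f_t(g')-f_t(g)$ for all paths $p$ from $g$ to $g'$. Since $G$ is one-ended,
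there is a unique such function with finite support, and $f_{\bar t}=-f_t$. There
are finitely many tracks up to translation. So there is a $k$ such that each
$f_t$ is supported within distance $k$ of the terminal vertices of the edges of
$t$.

By \eqref{faces}, the functions $f_t$ of the faces of a part $U$ add up to
$-\chi_U$. Let $W$ be the union of the parts that meet the closed ball of radius
$k$ about $1$. Adding over these parts gives $-\chi_W=\sum f_t$, where $t$ runs
over the tracks leading out of $W$. The right side vanishes at $1$ and the left
side does not.
\end{proof}

Lemma \ref{cut} already shows that such a group is not finitely presented. To get
further we construct a cube complex.

Fix $r\geq1$ and an $r$-partition $\mathcal P$. From now on a \emph{track} is a
track of some translate $g\mathcal P$, regarded only as a set of oriented edges.
A \emph{chamber} is a part of some translate $g\mathcal P$ together with its set
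of faces in that translate. Each edge leaving a chamber lies in exactly one of
its faces. A \emph{state} is a non-empty set of chambers any two of which are at
distance at most $2r$. The group $G$ acts on tracks, on chambers and on states,
in each case with finite stabilizers and finitely many orbits.

For a track $t$, let $t^-$ be the set of chambers with face $t$, and $t^+$ the
set of chambers with face $\bar t$. These sets are non-empty and disjoint. We say
that $t$ is \emph{available} at a state $\sigma$ if $t^-\subset\sigma$,
$t^+\cap\sigma=\emptyset$, and
\[\sigma t=(\sigma\setminus t^-)\cup t^+\]
is a state. In that case $\bar t$ is available at $\sigma t$ and leads back to
$\sigma$. Tracks $t,u$ are \emph{independent} if $t^-\cup t^+$ and $u^-\cup u^+$
are disjoint and their union is a state.

If independent tracks $t,u$ are both available at $\sigma$, then $u$ is available
at $\sigma t$. Indeed, each pair of chambers in the resulting set lies in
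$\sigma t$, in $\sigma u$, or in $t^+\cup u^+$. So we can form a cube complex as
follows. Its vertices are the states. It has an edge labelled $t$ from $\sigma$
to $\sigma t$, whose reverse is labelled $\bar t$. It has a cube for each set of
pairwise independent tracks available at a state.

\begin{lemma}\label{cube}
This complex has a $G$-invariant component $Z$ with the following properties.
\begin{enumerate}
\item[(a)] The universal cover $X$ of $Z$ is CAT(0), and $N=\pi_1Z$ embeds in a
right-angled Artin group.
\item[(b)] There is an extension $1\to N\to\Gamma\to G\to1$ in which $\Gamma$
acts properly and cocompactly on $X$.
\item[(c)] The map $F\to G$ lifts to a homomorphism $\varphi:F\to\Gamma$ which
factors through $G_r$.
\item[(d)] For each track $t$ there is a function $h_t:\Gamma\to\Z$ such that
\[h_t(n\gamma)=h_t(n)+h_t(\gamma),\qquad
h_t(\gamma\varphi(w))=h_t(\gamma)+t(g,w)\]
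for all $n\in N$, $w\in F$ and $\gamma\in\Gamma$, where $g$ is the image of
$\gamma$ in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be the right-angled Artin group with generators $x_t=x_{\bar t}^{-1}$,
where $x_t$ and $x_u$ commute if $t$ and $u$ are independent. The labels define a
map to the Salvetti complex of $A$ which embeds each link as a full subcomplex.
So (a) holds for every component. The complex is locally finite, and $G$ acts
properly and cocompactly on it.

Suppose that tracks $t$ and $u\neq t,\bar t$ each have an edge in the same ball
of radius $r$. We claim that they are independent. All chambers in $t^\pm$ and
$u^\pm$ meet the ball, so together they form a state. A chamber common to
$t^-\cup t^+$ and $u^-\cup u^+$ would have two distinct faces with edges in the
ball. The ball would then meet three parts of one translate of $\mathcal P$,
which is impossible. This proves the claim.

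For $g\in G$ let $\sigma(g)$ be the state consisting of all chambers containing
$g$. Let $e$ be an edge from $g$ to $g'$, and let $t_1,\dots,t_k$ be the tracks
containing $e$. They are pairwise independent by the claim, and
\[\sigma(g)\setminus\sigma(g')=\bigcup t_i^-,\qquad
\sigma(g')\setminus\sigma(g)=\bigcup t_i^+ .\]
Since $\sigma(g)\cup\sigma(g')$ is a state, the $t_i$ are available at
$\sigma(g)$. They span a cube, and we send $e$ to its diagonal from $\sigma(g)$
to $\sigma(g')$. This defines an equivariant map $\iota$ from the Cayley graph to
the complex. Let $Z$ be the component containing its image.

Let $\Gamma$ consist of the pairs $(g,\tilde g)$, where $\tilde g$ is a lift to
$X$ of the action of $g$ on $Z$. This gives (b). Fix a vertex $x_0\in X$ over
$\sigma(1)$. For $w\in F$, take the path from $1$ reading $w$ and lift its
$\iota$-image to a path starting at $x_0$. Let $\varphi(w)$ be the element of
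$\Gamma$, over the image of $w$ in $G$, which takes $x_0$ to the endpoint. Then
$\varphi$ is a homomorphism. If $p$ is a loop of length at most $r$, then by the
claim the label of $\iota(p)$ in $A$ is a product of commuting generators. The
exponent sum of $x_t$ in it is $t(p)=0$. So $\iota(p)$ is null-homotopic, which
proves (c).

Finally, let $h_t(\gamma)$ be the exponent sum of $x_t$ along a path from $x_0$
to $\gamma x_0$. The first identity in (d) holds because $N$ preserves labels.
The second holds because the exponent sum of $x_t$ along $\iota(p)$ is $t(p)$.
\end{proof}

\begin{corollary}
$G$ is a direct limit of groups acting properly and cocompactly on CAT(0) cube
complexes.
\end{corollary}

\begin{proof}
Since $\Gamma$ is finitely presented, the map $\Gamma\to G$ lifts to $G_{r'}$ for
large $r'$. After increasing $r'$, the composite $G_r\to\Gamma\to G_{r'}$ is the
natural map. Repeating this interleaves a sequence of groups $\Gamma$ with a
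subsequence of the $G_r$.
\end{proof}

Let $D$ and $R=D*G$ be the rings associated with the extension of Lemma
\ref{cube}.

\begin{lemma}\label{int}
If the order of every finite subgroup of $G$ divides $m$, then
$\rk P\in\frac1m\Z$ for every finitely generated projective $R$-module $P$.
\end{lemma}

\begin{proof}
Let $V\leq G$ be virtually cyclic. The ring $D*V$ is Noetherian, and it has
global dimension at most $1$ by \eqref{tor} applied to $V$. So its negative
$K$-groups vanish and $K_0(D*V)=G_0(D*V)$. By the corollary, the theorem of
Bartels and Lück applies to $G$. The Atiyah--Hirzebruch spectral sequence then
shows that $K_0(R)$ is generated by the images of the groups $K_0(D*V)$. By
Moody's theorem it is generated by the modules $R\otimes_{D*Q}P_0$, with $Q$
finite and $P_0$ finitely generated. The induction and restriction formulas for
von Neumann dimension show that such a module has rank $(\dim_DP_0)/|Q|$.
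\end{proof}

We next show that $R$ has weak dimension at most $1$. Fix a right $R$-module $M'$
and a left $R$-module $M$. Let $\Gamma$ act on $B=M'\otimes_\C M$ by
$\gamma(u\otimes v)=u\gamma^{-1}\otimes\gamma v$. For $H\leq N$ the coinvariants
are
\[B_H=M'\otimes_{\C H}M=M'\otimes_{D_H}M,\]
because the elements of $D$ which pass across the tensor sign form a division
ring. Put $C_i=(C_i(X;\C)\otimes_\C B)_N$. We have an exact sequence of
$\C G$-modules
\begin{equation}\label{res}
0\to L\to C_0\to M'\otimes_DM\to0,\qquad L=\partial C_1 .
\end{equation}

Let $\Lambda$ be the graph whose vertices are the pairs $\lambda=\{t,\bar t\}$,
two of them being adjacent if the tracks are independent. It has bounded degree,
and $G$ acts on it with finite vertex stabilizers. Let $\lk\lambda$ be the set of
neighbours of $\lambda$. Let $L_\lambda\subset L$ consist of the boundaries of
the chains carried by edges with label in $\lambda$. For a set $\mathcal S$ of
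vertices of $\Lambda$ put $L(\mathcal S)=\sum_{\lambda\in\mathcal S}L_\lambda$.

\begin{lemma}\label{local}
If $\lambda\notin\mathcal S$ then
$L_\lambda\cap L(\mathcal S)\subset L(\mathcal S\cap\lk\lambda)$.
\end{lemma}

\begin{proof}
The cubes of $Z$ with all labels in $\mathcal S\cup\{\lambda\}$ form a locally
convex subcomplex. An element of $L_\lambda\cap L(\mathcal S)$ is the boundary of
the $\lambda$-labelled part of a $1$-cycle $c$ on this subcomplex, with
coefficients in $B$. We may assume that $c$ lies on one component. Let
$X'\subset X$ be a component of the preimage of that component, and let $N'$ be
its stabilizer in $N$. Then $X'$ is convex and $c\in(C_1(X';\C)\otimes B)_{N'}$.

Let $Y$ be a hyperplane of $X'$ with label $\lambda=\{t,\bar t\}$, and let $H$ be
its stabilizer in $N'$. Distinct $N'$-translates of $Y$ do not cross, since they
have the same label. Orient the edges dual to them so that their label is $t$.
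The part of $c$ carried by these edges can be written as
$c_Y=\sum e_j\otimes b_j$ with each $e_j$ dual to $Y$. It suffices to show that
$\partial c_Y\in L(\mathcal S\cap\lk\lambda)$.

We claim that $\sum b_j=0$ in $B_H$. If so, $c_Y$ is a sum of terms
$(e-e')\otimes b$ with $e,e'$ dual to $Y$. As $Y$ is connected, we may take
$e,e'$ to be opposite sides of a square of $X'$. The other two sides $f,f'$ have
their label in $\mathcal S\cap\lk\lambda$, and
$\partial(e-e')=\pm\partial(f-f')$. So the lemma follows from the claim.

Define $\theta:C_1(X';\C)\to\C[N'/H]$ by sending an edge dual to $aY$ to $aH$,
for $a\in N'$, and all other edges to $0$. This is an equivariant cocycle. It
induces a map $\theta_*:H_1(N';B)\to B_H$ with $\theta_*[c]=\sum b_j$. We prove
that $\theta_*=0$. Since $M'$ and $M$ are direct sums of copies of $D$, we may
assume for this that $B=D\otimes_\C D$.

The tensor ring over $D$ of the bimodule $D\otimes_{D_H}D$ is a free ideal ring,
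and so embeds in a division ring $E$ \cite[Section 5.4]{C}. The element
$y=1\otimes1$ of $E$ commutes with $D_H$, and the map $u\otimes v\mapsto uyv$
embeds $B_H=D\otimes_{D_H}D$ in $E$.

Let $\eps$ be a central variable. Give an edge dual to $aY$ the weight
$1+\eps aya^{-1}\in E[[\eps]]$, its reverse the inverse weight, and all other
edges the weight $1$. The ordered product of the weights around a square is $1$.
So the product along a path in $X'$ depends only on its endpoints. Fix a vertex
$x\in X'$, and for $n\in N'$ fix a path $p_n$ from $x$ to $nx$. Let $\rho(n)$ be
the product of the weights along $p_n$, multiplied on the right by $n$. This
defines a ring homomorphism $\rho:\C N'\to E[[\eps]]$. If
$\theta(p_n)=\sum_is_ia_iH$ with $s_i=\pm1$, then
\[\rho(n)=n+\eps\dot n+O(\eps^2),\qquad \dot n=\sum_is_ia_iya_i^{-1}n .\]

Every class in $H_1(N';B)$ is represented by a cycle
$\sum_jp_{n_j}\otimes(u_j\otimes n_jv_j)$ with $u_j,v_j\in D$. The cycle
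condition reads
\begin{equation}\label{cyc}
\sum_ju_jn_j\otimes v_j=\sum_ju_j\otimes n_jv_j\quad\text{in }D\otimes_\C D .
\end{equation}
The image of this class under $\theta_*$, viewed in $E$, is
$\sum_ju_j\dot n_jv_j$.

Choose a $\C$-basis $(w_l)$ of the span of all the $v_j$ and $n_jv_j$. Write
$v_j=\sum_l\alpha_{jl}w_l$ and $n_jv_j=\sum_l\beta_{jl}w_l$. Let $\Theta$ be the
matrix over $\C N'$ with entries $\alpha_{jl}n_j-\beta_{jl}$. The column
$w=(w_l)$ satisfies $\Theta w=0$. By \eqref{cyc}, the row $u=(u_j)$ satisfies
$u\Theta=0$. Write $\rho(\Theta)=\Theta+\eps\dot\Theta+O(\eps^2)$. Then
$\sum_ju_j\dot n_jv_j=u\dot\Theta w$.

Change bases over $D$ so that $\Theta$ has an identity block of size $k$ in the
upper left corner and zeros elsewhere. By (D2), the rank of $\rho(\Theta)$ over
$E((\eps))$ is at most $k$. So the Schur complement of its upper left block is
zero. This complement is $\eps\dot\Theta_{22}+O(\eps^2)$, where $\dot\Theta_{22}$
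is the lower right block of $\dot\Theta$. Hence $\dot\Theta_{22}=0$. In the new
bases the first $k$ coordinates of $u$ and of $w$ vanish, so $u\dot\Theta w=0$.
This proves the claim.
\end{proof}

\begin{lemma}\label{flat}
$\Tor_2^R(M',M)=0$ for all $M'$ and $M$.
\end{lemma}

\begin{proof}
The $\C G$-modules $C_0$ and $\bigoplus_\lambda L_\lambda$ are sums of modules
induced from finite subgroups, so they are projective. By \eqref{tor} and
\eqref{res}, it suffices to find an equivariant section of the sum map
$\bigoplus_\lambda L_\lambda\to L$.

For each pair $(\lambda,\mathcal A)$ with $\mathcal A\subset\lk\lambda$, choose a
linear complement $L_{\lambda,\mathcal A}$ to $L_\lambda\cap L(\mathcal A)$ in
$L_\lambda$. Such pairs have finite stabilizers, so by Maschke's theorem we can
arrange that $gL_{\lambda,\mathcal A}=L_{g\lambda,g\mathcal A}$.

Let $q$ be the maximal degree of $\Lambda$, and let $\Xi$ be the compact space of
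proper colourings of $\Lambda$ with the colours $0,\dots,q$. For $\xi\in\Xi$ put
$L_\lambda^\xi=L_{\lambda,\mathcal A}$, where $\mathcal A$ is the set of
neighbours of $\lambda$ of smaller colour. We claim that
\[L=\bigoplus_\lambda L_\lambda^\xi .\]
These spaces span $L$, by induction on the colour. Suppose that
$\sum b_\lambda=0$ is a non-trivial relation with $b_\lambda\in L_\lambda^\xi$.
Take $\lambda$ of largest colour with $b_\lambda\neq0$. The neighbours of
$\lambda$ occurring in the relation all have smaller colour. So Lemma \ref{local}
gives $b_\lambda\in L(\mathcal A)$, and hence $b_\lambda=0$, a contradiction.

We obtain linear sections $s_\xi:L\to\bigoplus L_\lambda$ with
$s_{g\xi}(gb)=gs_\xi(b)$. For fixed $b$ the map $\xi\mapsto s_\xi(b)$ is locally
constant. Indeed, the decomposition of $b$ stays valid as long as we keep the
colours of the finitely many $\lambda$ occurring in it and of their neighbours.
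So this map takes finitely many values.

There is a $G$-invariant probability measure $\mu$ on $\Xi$ (compare
\cite[Section 5]{A}). To get one, colour $\Lambda$ in rounds. In each round every
vertex draws an independent uniform number in $[0,1]$. An uncoloured vertex whose
number exceeds those of all its neighbours takes the least colour they have not
used. Almost surely every vertex is eventually coloured. Now
$s(b)=\int s_\xi(b)\,d\mu(\xi)$ is an equivariant section.
\end{proof}

\begin{lemma}\label{summand}
Let $\delta$ be an $a\times b$ matrix with entries in $\varphi(\C F)$. Then
$\ker\delta=\{\kappa\in R^a:\kappa\delta=0\}$ is a direct summand of $R^a$.
\end{lemma}

\begin{proof}
The image $J=R^a\delta$ is a submodule of $R^b$, so it is flat by Lemma
\ref{flat}. Finitely presented flat modules are projective. It is therefore
enough to show that $\ker\delta$ is finitely generated.

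Write $\delta$ as a finite sum $\sum_w\varphi(w)\delta_w$ with complex matrices
$\delta_w$. Let $\kappa\in\ker\delta$, and write $\kappa=\sum_g\kappa_g$ with
$\kappa_g$ supported at $g$. For a track $t$ of $\mathcal P$ put
\[z_t=\sum_{g,w}t(g,w)\,\kappa_g\varphi(w)\delta_w\in R^b .\]
Then $z_{\bar t}=-z_t$, and only finitely many $z_t$ are non-zero. Each $z_t$ is
supported in a ball centred at a vertex of $t$, whose radius $k_1$ does not
depend on $t$ or $\kappa$. For a part $U$ of $\mathcal P$ put
$\kappa_U=\sum_{g\in U}\kappa_g$. By \eqref{faces} and $\kappa\delta=0$,
\begin{equation}\label{zt}
\sum_{t\text{ a face of }U}z_t=\kappa_U\delta-(\kappa\delta)_U=\kappa_U\delta .
\end{equation}

We show that $z_t\in J$. Let $\nabla$ be the derivation of $D$ given by (D3) for
$h_t|_N$. Extend it additively to $R$ by
\[\nabla(d\gamma)=(\nabla d+h_t(\gamma)d)\gamma\qquad(d\in D,\ \gamma\in\Gamma).\]
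The first identity of Lemma \ref{cube}(d) shows that this is well defined. The
second gives $\nabla(\kappa\delta)=(\nabla\kappa)\delta+z_t$. Hence
$z_t=-(\nabla\kappa)\delta\in J$.

The elements of $J$ supported in the ball of radius $k_1$ about $1$ form a
finite-dimensional left $D$-space. So they all have preimages supported in some
ball of radius $k_2$ about $1$. Multiplying on the left by $\gamma_g$, we see
that the same holds for balls about $g$. We may thus choose $y_t\in R^a$,
supported within distance $k_2$ of $t$, such that $y_t\delta=z_t$ and
$y_{\bar t}=-y_t$. We take $y_t=0$ when $z_t=0$. Then
\[\kappa=\sum_{U\in\mathcal P}\Big(\kappa_U-\sum_{t\text{ a face of }U}y_t\Big).\]
This sum is finite. By \eqref{zt} each term lies in $\ker\delta$, and it is
supported in a ball whose radius $k_3$ does not depend on $U$ or $\kappa$. So
$\ker\delta$ is generated by its elements supported in the ball of radius $k_3$
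about $1$. These form a finite-dimensional $D$-space.
\end{proof}

\begin{thm1}
Let $G$ be a finitely generated one-ended group whose finite subgroups have
bounded order. Then $\asdim G\geq 2$.
\end{thm1}

\begin{proof}
Suppose that $\asdim G\leq1$. Let $m$ be a common multiple of the orders of the
finite subgroups, and put $q=m|S|+1$. Apply Lemma \ref{cut} repeatedly, each time
at a scale larger than the lengths of the loops already found. We get tracks
$t_1,\dots,t_q$ of various partitions and loops $p_1,\dots,p_q$ with
\[t_j(p_j)\neq0,\qquad t_j(gp_i)=0\quad\text{for all }i<j\text{ and }g\in G.\]
Let $p_i(g,s)$ be the signed number of times $p_i$ crosses the edge $(g,s)$.
Define rows $\tau_j$ and columns $\pi_i$ over $\Z G$, indexed by $S$, by
\[(\tau_j)_s=\sum_gt_j(g,s)\,g,\qquad(\pi_i)_s=\sum_gp_i(g,s)\,g^{-1}.\]
Then $\tau_j\pi_i=\sum_gt_j(gp_i)\,g$. Hence
\begin{equation}\label{tri}
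\tau_j\pi_j\neq0,\qquad\tau_j\pi_i=0\quad\text{for }i<j .
\end{equation}

Lift all entries to $\Z F$. For $r$ large, the finitely many equalities in
\eqref{tri} hold in $\Z G_r$. Construct $\Gamma$ and $R$ for such an $r$. The
images of the lifts under $\varphi$ satisfy \eqref{tri} in $\Z\Gamma\subset R$.
The equalities hold because $\varphi$ factors through $G_r$, and the inequalities
hold because $\Gamma$ maps onto $G$.

Put $P_j=\{\kappa\in R^S:\kappa\pi_1=\dots=\kappa\pi_j=0\}$, so that $P_0=R^S$.
By Lemma \ref{summand} each $P_j$ is a direct summand of $R^S$, and hence of
$P_{j-1}$. Since $\tau_j\in P_{j-1}\setminus P_j$, the quotient $P_{j-1}/P_j$ is
a non-zero finitely generated projective module. By Lemma \ref{int} its rank is
at least $1/m$. Therefore $|S|=\rk P_0\geq q/m>|S|$, a contradiction.
\end{proof}

To remove the assumption on ends we use the following form of accessibility.

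\begin{thm}[Linnell \cite{Li}]
A finitely generated group whose finite subgroups have bounded order is the
fundamental group of a finite graph of groups with finite edge groups and
finitely generated vertex groups with at most one end.
\end{thm}

\begin{thm2}
A finitely generated group $G$ with $\asdim G\leq1$ is virtually free if and only
if it is finitely presented, if and only if its finite subgroups have bounded
order. If $G$ is torsion-free then it is free.
\end{thm2}

\begin{proof}
A finitely generated virtually free group has the other two properties. The
finitely presented case is the theorem of \cite{G,JS}. Suppose that the finite
subgroups have bounded order, and take Linnell's splitting. The vertex groups
have asymptotic dimension at most $1$, so by Theorem 1 none of them is one-ended.
Thus they are all finite, and $G$ is virtually free \cite{Se}. If $G$ is
torsion-free they are trivial, and $G$ is free.
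\end{proof}

\begin{corollary}
A countable torsion-free group has asymptotic dimension at most $1$ if and only
if it is locally free.
\end{corollary}

\begin{remark}
Lemma \ref{cube} also shows, with no assumption on torsion, that an infinite
group $G$ with property (T) has $\asdim G\geq2$. Indeed, $G$ is a quotient of a
finitely presented group with property (T) \cite{Sh}. If $\asdim G\leq 1$, the
quotient map factors through one of the groups $\Gamma$. Its image in $\Gamma$
fixes a point of $X$ \cite{NR}, and so is finite.
\end{remark}

We turn to the example. Call a group \emph{admissible} if it is hyperbolic, is
virtually the fundamental group of a compact special cube complex, and has a
finite index subgroup with first Betti number $b_1\geq2$. We use two results on
an admissible group $\Delta$.
\begin{itemize}
\item Wise's Special Quotient Theorem \cite[Chapter 12]{W}. Every quasiconvex
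subgroup has a finite index subgroup $V'$ such that
$\Delta/\langle\!\langle V'\rangle\!\rangle$ is hyperbolic and virtually compact
special.
\item Shepherd's theorem \cite[Theorem 1.6]{She}. Let $V_1,\dots,V_k$ be
quasiconvex, and suppose that conjugates of $V_i$ and $V_j$ have finite
intersection whenever $i\neq j$. Then there are a finite index normal subgroup
$\dot\Delta$ and homomorphisms $\rho_i:\dot\Delta\to V_i$ such that $\rho_i$ is
the identity on $V_i\cap\dot\Delta$ and is trivial on
$gV_jg^{-1}\cap\dot\Delta$ for all $j\neq i$ and $g\in\Delta$.
\end{itemize}

\begin{lemma}\label{kill}
Let $\Delta$ be admissible, and let $\Delta_1$ be a finite index normal subgroup
with $b_1\geq2$. Let $V\leq\Delta_1$ be quasiconvex, and suppose that its image
spans a proper subspace of $H_1(\Delta_1;\Q)$. Then $\Delta$ has an admissible
quotient, with kernel contained in $\Delta_1$, in which $V$ has finite image.
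\end{lemma}

\begin{proof}
The group $\Delta$ acts on $H_1(\Delta_1;\Q)$ through a finite quotient. Choose
$a\in\Delta_1$ whose class avoids the finitely many translates of the span of
$V$. Choose $b\in\Delta_1$ whose class avoids these and also the translates of
the line spanned by $a$. Then Shepherd's theorem applies to $\langle a\rangle$,
$\langle b\rangle$ and $V$. It gives a homomorphism $\dot\Delta\to\Z^2$ with
image of finite index, which kills all conjugates of $V\cap\dot\Delta$. Apply
Wise's theorem to $V\cap\dot\Delta$. The homomorphism to $\Z^2$ descends to the
image of $\dot\Delta$ in the quotient, so the quotient is admissible.
\end{proof}

\begin{lemma}\label{colour}
Let $\Delta$ be admissible, with a fixed finite generating set. Let
$\Delta'\leq\Delta$ have finite index, and let $r\geq1$. Then $\Delta$ has an
admissible quotient, with kernel in $\Delta'$, which has a $2$-colouring with the
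following properties. It is invariant under a finite index subgroup, and its
monochromatic $r$-chains have uniformly bounded diameter.
\end{lemma}

\begin{proof}
First, some finite index subgroup $\Sigma\leq\Delta$ is an HNN extension over a
quasiconvex subgroup. Indeed, a special subgroup of finite index is infinite, so
it splits non-trivially over the subgroup $C$ of some hyperplane. This subgroup
is quasiconvex and separable \cite{HW}. If the splitting is an amalgam, take a
finite quotient in which the image of $C$ is proper in the images of both
factors. The quotient of the Bass--Serre tree by the kernel is a finite graph
with all valences at least $2$. A non-separating edge of it gives an HNN
splitting of the kernel.

Let $T$ be the Bass--Serre tree of $\Sigma$. Let $h$ denote both the exponent sum
of the stable letter and the corresponding height function on $T$. Choose a
$\Sigma$-equivariant map $f$ from $\Delta$ to the vertices of $T$. There is an
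integer $\ell\geq1$ such that $d(f(x),f(x'))\leq\ell$ whenever $d(x,x')\leq r$.
Colour $x\in\Delta$ by the parity of $\lfloor h(f(x))/\ell\rfloor$. This
colouring is invariant under $\Sigma'=h^{-1}(2\ell\Z)\leq\Sigma$.

Let $T_0$ be a component of the part of $T$ with heights in $[0,3\ell]$, and let
$V$ be its stabilizer in $\Sigma$. Then $V\leq\ker h$. Also $V$ is a vertex group
in a splitting of $h^{-1}((3\ell+1)\Z)$ over a quasiconvex subgroup, so it is
quasiconvex \cite[Proposition 1.2]{B}. The group $V$ contains the stabilizers of
the vertices of $T_0$ and is transitive on the vertices of $T_0$ of each height.
Hence $f^{-1}(T_0)$ is a finite union of cosets $Vx$.

Along a monochromatic $r$-chain the integer $\lfloor h(f(x))/\ell\rfloor$ has a
constant value $j$. So the image of the chain lies in one component of the part
of $T$ with heights in $[(j-1)\ell,(j+2)\ell]$. That component is a translate of
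$T_0$. Thus the chain lies in a translate of $f^{-1}(T_0)$.

Choose a finite index normal subgroup $\Delta_1$ of $\Delta$ with $b_1\geq2$,
contained in $\Delta'\cap\Sigma'$. Since $h$ is non-zero on $\Delta_1$ and zero
on $V$, Lemma \ref{kill} applies to $V\cap\Delta_1$. The colouring descends to
the resulting quotient. Monochromatic $r$-chains in the quotient lift to such
chains in $\Delta$. So each of them lies in a translate of the image of
$f^{-1}(T_0)$, which is finite.
\end{proof}

\begin{thm3}
There is an infinite $2$-generated torsion group of asymptotic dimension $1$
which is not a direct limit of virtually free groups.
\end{thm3}

\begin{proof}
The triangle group $\Delta_0=\langle a,b\mid a^2,b^3,(ab)^7\rangle$ is
admissible. Enumerate its elements as $g_1,g_2,\dots$. We form a sequence of
admissible quotients. At stage $r$ we first apply Lemma \ref{colour} at scale
$r$. We then apply Lemma \ref{kill} to a finite index subgroup of
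$\langle g_r\rangle$, which gives $g_r$ finite order. At every step we keep the
kernel inside a finite index subgroup preserving all colourings constructed so
far, so that these colourings descend.

Let $G$ be the direct limit. It is a torsion group. It is infinite, since
otherwise it would be finitely presented and equal to a term of the sequence.
Each colouring descends to $G$. Monochromatic $r$-chains for the $r$th colouring
lift to stage $r$, so they have uniformly bounded diameter. Hence $\asdim G=1$.

If $G$ were a direct limit of virtually free groups, then the surjection
$\Delta_0\to G$ would factor through one of them, as $\Delta_0$ is finitely
presented. But every action of $\Delta_0$ on a tree has a fixed point \cite{Se},
so its image in a virtually free group is finite.
\end{proof}

\begin{remark}
By Theorem 2, a finitely generated group of asymptotic dimension $1$ which is not
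virtually free has arbitrarily large finite subgroups. We do not know whether it
must have an infinite locally finite subgroup.
\end{remark}

\end{document}
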